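\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title{Square-Root Growth of Partial Pivoting \\ for All Sub-Gaussian Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gaussian elimination with partial pivoting is the standard method for dense linear systems. Its growth factor can be as large as $2^{n-1}$, yet in experiments it is small on random matrices, whatever the distribution of the entries. We prove this universality with the optimal exponent. If the entries are independent and sub-Gaussian with a common mean and variance, then for every $p$ the growth factor is at most $\sqrt n\,e^{C\sqrt{\log n}}$ with probability at least $1-n^{-p}$. Trefethen's square-root conjecture thus holds for all such matrices, including those with $\pm1$, $0/1$ or uniform entries. The proof shares a feature with the analysis of Orthogonal Matching Pursuit: a near-isometry survives orthogonalization against the vectors that a greedy method has chosen. We also show that a perturbation of size $\sigma$ of any matrix of norm at most one has growth at most $n^{1/2+o(1)}\sigma^{-O(\log\log n)}$, improving Sankar's bound $(n/\sigma)^{O(\log n)}$.
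\end{abstract}

\section{Introduction}

\subsection{Gaussian Elimination with Partial Pivoting}

Let $M$ be a real $n\times n$ matrix with columns $m_1,\dots,m_n$. Gaussian elimination with partial pivoting (GEPP) is a greedy method. At each step it selects the row with the largest entry in the current column and uses it to clear that column. Algorithm~\ref{alg} states the method without moving any rows. We work in exact arithmetic. Ties are broken by any ordering of the rows that depends only on the indices already selected, which covers the usual rule of taking the first maximal entry after the interchanges.

\begin{algorithm}[t]
\caption{Gaussian elimination with partial pivoting}\label{alg}
\begin{algorithmic}
\STATE \textbf{input:} $M$
\STATE \textbf{initialize:} $\Lambda^0=\emptyset$, and $w_i^0=e_i$ for $1\le i\le n$
\FOR{$k=0,\dots,n-1$}
\STATE
\begin{tabular}{ll}
\textbf{match:} & $h^k(i)=\langle w_i^k,m_{k+1}\rangle$ for $i\notin\Lambda^k$\\
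\textbf{identify:} & $i_{k+1}=\arg\max_i|h^k(i)|$, \ $\Lambda^{k+1}=\Lambda^k\cup\{i_{k+1}\}$\\
 & $u_{k+1}=h^k(i_{k+1})$ \ (stop if $u_{k+1}=0$)\\
\textbf{update:} & $w_i^{k+1}=w_i^k-\big(h^k(i)/u_{k+1}\big)\,w^k_{i_{k+1}}$ for $i\notin\Lambda^{k+1}$
\end{tabular}
\ENDFOR
\end{algorithmic}
\end{algorithm}

We say that \emph{stage} $k\in\{0,\dots,n-1\}$ is reached if the pivots $u_1,\dots,u_k$ are nonzero. All stages are reached when $M$ is nonsingular, and ``every stage'' will mean every stage that is reached. The numbers $\langle w_i^k,m_j\rangle$ with $i\notin\Lambda^k$ and $j>k$ form the Schur complement at stage $k$. The stability of GEPP is governed by the \emph{growth factor}
\[
\rho(M)=\frac{\max_{k,i,j}|\langle w_i^k,m_j\rangle|}{\max_{i,j}|M_{ij}|}.
\]

In the worst case $\rho=2^{n-1}$~\cite{Wil}. There are two standard approaches to explaining why such values are not seen in practice. The first is average-case analysis. Trefethen and Schreiber~\cite{TS} observed slow growth for random matrices, with much the same behavior for normal, uniform and discrete entries. Trefethen's conjecture, formulated for normal entries in~\cite[Lecture 22]{TB}, is that
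\begin{equation}\label{eq:conj}
\Prob(\rho>n^\alpha)\le n^{-p}\quad\text{for all }\alpha>\tfrac12,\ p>0\text{ and all sufficiently large }n.
\end{equation}
The second approach is smoothed analysis~\cite{SST}, in which an arbitrary matrix is perturbed by a small random one. The difficulty in both is that the selected submatrix depends on the data in a complicated way.

\subsection{Near-Isometry after Orthogonalization}

The same difficulty arises for Orthogonal Matching Pursuit, where Davenport and Wakin~\cite{DW} overcame it as follows. Let $P_\Lambda^\perp$ be the projection orthogonal to the selected columns of a matrix $\Phi$. They wrote the residual as $P^\perp_\Lambda\Phi$ applied to the undiscovered part of the signal. They then used the fact that $P_\Lambda^\perp\Phi$ inherits the restricted isometry property on the unselected columns, whatever $\Lambda$ may be. An induction over the iterations then needs no information about how the choices were made.

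Our induction for GEPP resembles theirs, but the projection is different. The $k$ selected rows, restricted to the first $k$ columns, span $\R^k$, so exact orthogonalization leaves nothing. We use instead the regularized projection
\[
P_\eta(X)=\eta\,(XX^T+\eta I)^{-1},\qquad\eta>0,
\]
which tends to the projection orthogonal to the columns of $X$ as $\eta\to0$. It retains the directions that those columns cover only weakly. As long as there are more than about $\log n$ such directions, every unselected row has nearly the same length after this orthogonalization. It then does not matter which row is selected next.

\subsection{Contributions}

Section~\ref{sec:obs} records three elementary properties of GEPP. The analysis in Section~\ref{sec:analysis} has three parts: (1)~the orthogonalized rows and columns have predictable lengths; (2)~by induction, the selected submatrix therefore has only $O(\log n)$ small singular values; and (3)~pivoting prevents much growth in so few directions. The outcome is Theorem~\ref{thm:main}, which gives $\rho\le\sqrt n\,e^{C\sqrt{\log n}}$ with probability at least $1-n^{-p}$ for independent centered sub-Gaussian entries of equal variance. In particular (\ref{eq:conj}) holds for all these distributions. No density or symmetry is assumed, and the exponent $1/2$ cannot be lowered.

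Section~\ref{sec:ext} contains two extensions. Theorem~\ref{thm:mean} allows a nonzero common mean. Theorem~\ref{thm:smooth} gives the smoothed bound $\sqrt n\,e^{C\sqrt{\log n}}\sigma^{-C\log\log n}$.

\subsection{Context}

The closest published result is that of Huang and Tikhomirov~\cite{HT}, who proved that $\rho$ is polynomially bounded with high probability for Gaussian entries. We also know of two 2026 preprints, which we cite from memory and on which nothing below depends. Urschel~\cite{Ur} announced a proof of (\ref{eq:conj}) for Gaussian entries, so we claim no priority for that case. Spielman and Yu~\cite{SY} announced that, for Gaussian entries, growth $t$ has at least inverse quasi-polynomial probability in $t$. For general sub-Gaussian entries, and for random signs in particular, we are not aware of any earlier polynomial bound.

In the smoothed model, Sankar, Spielman and Teng~\cite{SST} treated elimination without pivoting. For partial pivoting, the best bound known to us is Sankar's $(n/\sigma)^{O(\log n)}$ for Gaussian perturbations~\cite{San}. Theorem~\ref{thm:smooth} reduces the exponent of $n$ to $1/2+o(1)$ and that of $1/\sigma$ to $O(\log\log n)$, and it permits discrete perturbations. The bound is polynomial when $\sigma\ge n^{-O(1/\log\log n)}$. We do not obtain a polynomial bound when $\sigma$ is a fixed negative power of $n$.

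Several ingredients have precedents. Huang and Tikhomirov already used the small singular values of the selected submatrix and the fact that unselected rows do not affect it. Moving the parameter of a resolvent after each rank-one update resembles the barrier method~\cite{BSS,SV} and the method of characteristics in random matrix theory~\cite{vSW}. Our volume argument is a variant of Wilkinson's bound for complete pivoting~\cite{Wil}, modified to tolerate some arbitrarily small pivots. Lemma~\ref{lem:pivot} uses the notion of an incompressible vector from~\cite{RV08}, and Lemma~\ref{lem:few} is a crude overcrowding estimate in the spirit of~\cite{Ng}.

\subsection{Notation}

Throughout, $G$ is an $n\times n$ matrix with independent real entries satisfying
\[
\E G_{ij}=0,\qquad \E G_{ij}^2=1,\qquad \E\exp(G_{ij}^2/b^2)\le2 .
\]
Except in Section~\ref{sec:mean}, $M=A+G$, where $A$ is deterministic and each of its rows and columns has Euclidean norm at most $\kappa$, with $\kappa\ge2$. The main theorem concerns $A=0$ and $\kappa=2$. We put
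\[
\ell=\log n,\qquad L=\kappa^2+\ell .
\]
We fix $p>0$. The constants $c,C>0$ may change from line to line and depend only on $b$ and $p$. We assume that $n$ is large in terms of $b$ and $p$. \emph{With high probability} means with probability $1-O(n^{-p-1})$.

The Euclidean and operator norms are written $\|\cdot\|$, and the Frobenius norm $\|\cdot\|_F$. By $M_{I,k}$ we mean the submatrix formed by the rows in $I$ and the first $k$ columns. The $\sigma$-field generated by the first $k$ columns is $\cF_k$. At stage $k$ we set
\[
B_k=M_{\Lambda^k,k},\qquad B_k'=M_{\Lambda^k,k+1},\qquad \omega_k=\max_{i\notin\Lambda^k}\|w_i^k\| .
\]
If $s_1,\dots,s_k$ are the singular values of $B_k$, we define
\[
Z(k,\eta)=\tr P_\eta(B_k)=\sum_{a=1}^k\frac{\eta}{s_a^2+\eta}.
\]
This is a smoothed count of the singular values below $\sqrt\eta$, and it increases with $\eta$.

We use four standard inequalities. Let $g$ be a vector of distinct entries of $G$, and let $s\ge1$.
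\begin{itemize}
\item[(T1)] If $0\preceq Q\preceq I$, then $|g^TQg-\tr Q|\le C(\sqrt{s\tr Q}+s)$ with probability at least $1-2e^{-s}$. This is the Hanson--Wright inequality~\cite[Theorem 1.1]{RV13}.
\item[(T2)] If $Q$ has $d$ orthonormal rows, then $\Prob(\|Qg-y\|\le\frac13\sqrt d)\le2e^{-cd}$ for every $y$~\cite[Corollary 2.4]{RV13}.
\item[(T3)] A fixed $d\times d'$ submatrix of $G$ has norm at most $C\sqrt{d+d'+s}$ with probability at least $1-2e^{-s}$~\cite[Theorem 4.4.5]{Ver}.
\item[(T4)] For every nonzero vector $w$, every $y\in\R$ and every $a>0$,
\[
\Prob(|\langle w,g\rangle-y|\le a)\le C\,\nu(w,a)^{-1/2},\qquad \nu(w,a):=\sum_i\min\{1,w(i)^2/a^2\}.
\]
This is the Kolmogorov--Rogozin inequality~\cite[Chapter 2]{Pet} with interval lengths $c\min\{|w(i)|,a\}$. It applies because, by the Paley--Zygmund inequality, an entry of $G$ lies in any given interval of length $c$ with probability at most $1-c$.
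\end{itemize}

\section{Observations}\label{sec:obs}

First, GEPP does not look ahead. The set $\Lambda^k$ and the vectors $w_i^k$ are $\cF_k$-measurable, so they are independent of $m_{k+1},\dots,m_n$. By induction, $w_i^k$ is supported on $\Lambda^k\cup\{i\}$, has entry $1$ at $i$, and is orthogonal to $m_1,\dots,m_k$. Since the multipliers in the update have modulus at most one,
\begin{equation}\label{eq:double}
\omega_0=1,\qquad\omega_{k+1}\le2\omega_k .
\end{equation}

Second, rows have no influence until they are selected. Suppose that stage $k$ is reached and that $I\cap\Lambda^k=\emptyset$. Replace the rows in $I$ by zero and run the algorithm again. By induction, in each of the first $k$ steps the matching values are unchanged outside $I$ and are zero on $I$, so the same pivot is selected. Thus, on this event, $B_k$ and $B_k'$ coincide with matrices that are independent of the rows in $I$. (We define the latter arbitrarily if the second run does not reach stage $k$.)

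Third, a long vector $w=w_i^k$ has many large entries. For $j\le k$, subtract from $m_j$ the combination of $m_1,\dots,m_{j-1}$ that makes it vanish on $\Lambda^{j-1}$. The remaining entries of the resulting vector are the numbers $h^{j-1}(\cdot)$, so its largest entry in modulus is at $i_j$. As $w$ is orthogonal to this vector,
\[
|w(i_j)|\le1+\sum_{j<j'\le k}|w(i_{j'})| .
\]
Start from $1$ and add the numbers $|w(i_j)|$ in the order $j=k,\dots,1$. No term more than doubles the running sum. Hence, if $q$ of these numbers exceed $a$, then
\begin{equation}\label{eq:scales}
\|w\|\le\|w\|_1\le2^q(1+ka).
\end{equation}

\section{Analysis}\label{sec:analysis}

We need two preliminary lemmas, both proved in the Appendix. For $0\le r\le n-k$, let $V_r(k)$ be the largest $r$-dimensional volume of a parallelepiped spanned by $r$ of the vectors $w_i^k$, $i\notin\Lambda^k$. We set $V_0(k)=1$. Hadamard's inequality gives $V_r(k)\le\omega_k^r$.

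\begin{lemma}\label{lem:vol}
Suppose that stage $k+1$ is reached and $0\le r\le n-k-1$. Let $\Theta$ bound the norm of the projection of $m_{k+1}$ onto the span of any $r+1$ of the vectors $w_i^k$. Then
\[
V_r(k+1)\le(r+1)V_r(k)\qquad\text{and}\qquad|u_{k+1}|\,V_r(k+1)\le\Theta\,V_{r+1}(k).
\]
\end{lemma}

\begin{lemma}\label{lem:routine}
With high probability the following hold for all $k$.
\begin{itemize}
\item[(a)] $\|G_{I,k}\|\le C\sqrt{|I|\ell}$ whenever $|I|\ge k$.
\item[(b)] If $k>\ell^4$, then within the first $k$ columns, each row of $M$ is at distance at least $\frac14\sqrt k$ from the span of any $\lfloor\sqrt k\rfloor$ other rows.
\item[(c)] If stage $k$ is reached, $j>k$ and $r\ge1$, then the projection of $m_j$ onto the span of any $r$ of the vectors $w_i^k$ has norm at most $\kappa+C\sqrt{r\ell}$.
\end{itemize}
\end{lemma}

By part (c) with $r=1$, it suffices to bound $\omega_k$. Our starting point is the following near-isometry. We will apply it $O(n^4)$ times, so with high probability all applications succeed together.

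\begin{lemma}\label{lem:iso}
Fix $k$, and consider either of the following situations.
\begin{itemize}
\item[(i)] An index $i$ is fixed, $v^T=M_{\{i\},k+1}$, and the matrices $Q$ and $X$ are functions of $B_k'$.
\item[(ii)] An index $j>k$ is fixed, $v=m_j|_{\Lambda^k}$, and $Q$ and $X$ are $\cF_k$-measurable.
\end{itemize}
Assume $0\preceq Q\preceq I$. Outside an event of probability $n^{-p-10}$, if stage $k$ is reached (and $i\notin\Lambda^k$ in the first situation), then
\[
|v^TQv-\tr Q|\le C\big(\sqrt{L\tr Q}+L\big),\qquad\|Xv\|\le C\sqrt L\,\|X\|_F .
\]
\end{lemma}

\begin{proof}
In situation (i), the second observation lets us replace $Q$ and $X$ by matrices independent of row $i$. In situation (ii), we condition on $\cF_k$. We may therefore regard $Q$ and $X$ as fixed and write $v=a+g$ with $\|a\|\le\kappa$. The first bound follows from (T1) with $s=C\ell$, since $a^TQa\le\kappa^2$ and $|a^TQg|\le\kappa(g^TQg)^{1/2}$. The second follows by applying the first to $X^TX/\|X\|_F^2$.
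\end{proof}

Since the lemma covers every candidate row, it covers the one that GEPP selects. This allows an induction over the stages. We write $\cH(J,\theta)$ for the statement
\[
Z\big(k,\theta/(k+1)\big)\le J\quad\text{at every stage }k .
\]

\begin{lemma}\label{lem:barrier}
There are constants $c\le1$ and $C$ such that $\cH(CL,c)$ holds with high probability.
\end{lemma}

\begin{proof}
Fix $T<n$ and a constant $C_1\ge1$ to be chosen below. For $0\le k\le T$ define the deterministic numbers
\[
\tau_k=T-k+4C_1^2L,\qquad z_k=\tau_k-C_1\sqrt{L\tau_k},\qquad\eta_0=z_0,\qquad\eta_{k+1}=(1-2/z_k)\eta_k .
\]
Then $\tau_k/2\le z_k\le\tau_k$, and
\begin{equation}\label{eq:z}
z_{k+1}\ge z_k-1+\tfrac13C_1\sqrt{L/z_k}.
\end{equation}
We claim that at every stage $k\le T$,
\begin{equation}\label{eq:inv}
\eta_k+Z(k,\eta_k)\le z_k .
\end{equation}
This holds for $k=0$. Assume it for some $k<T$, suppose that stage $k+1$ is reached, and abbreviate $\eta=\eta_k$, $z=z_k$, $Z=Z(k,\eta)$ and $\epsilon=2/z$.

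The matrix $B_k'$ arises from $B_k$ by appending a column $v$, and $B_{k+1}$ arises from $B_k'$ by appending a row $x^T$. Put
\[
P_1=P_\eta(B_k),\qquad P_2=P_\eta\big((B_k')^T\big),\qquad P_3=P_\eta(B_{k+1}^T).
\]
By the Sherman--Morrison formula, appending a column $v$ to a matrix $X$ subtracts $Pvv^TP/(\eta+v^TPv)$ from $P=P_\eta(X)$. This changes $\tr P$ by at most $1$ and $\tr P^2$ by at most $2$. Passing from $P_\eta(B_k')$ to $P_2$ adds one eigenvalue, equal to $1$. Therefore
\begin{equation}\label{eq:trace}
\tr P_3=Z+1-\frac{v^TP_1^2v}{\eta+v^TP_1v}-\frac{x^TP_2^2x}{\eta+x^TP_2x}.
\end{equation}
Moreover, with $q=\tr P_1^2\le Z$, we have $\tr P_a=Z+O(1)$ and $\tr P_a^2=q+O(1)$ for $a=2,3$.

Apply Lemma~\ref{lem:iso} to the four quadratic forms in (\ref{eq:trace}). Since $\eta+Z\le z$ and $z\ge L$, each numerator is at least $q-C\sqrt{Lz}$ and each denominator is at most $z+C\sqrt{Lz}$. Each fraction is thus at least $q/z-2C\sqrt{L/z}$, and so
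\[
\tr P_3\le Z+1-\epsilon q+C\sqrt{L/z}.
\]
Now replace $\eta$ by $\eta_{k+1}=(1-\epsilon)\eta$. An eigenvalue $\pi$ of $P_3$ becomes
\[
\frac{(1-\epsilon)\pi}{1-\epsilon\pi}\le\pi-\epsilon(\pi-\pi^2).
\]
The trace therefore drops by at least $\epsilon(Z-q)-C\epsilon$. The two terms containing $q$ cancel, which leaves
\[
\eta_{k+1}+Z(k+1,\eta_{k+1})\le(1-\epsilon)(\eta+Z)+1+C\sqrt{L/z}\le z-1+C\sqrt{L/z}.
\]
Here $C$ does not depend on $C_1$. Taking $C_1\ge3C$ and using (\ref{eq:z}) proves (\ref{eq:inv}).

It remains to estimate $\eta_T$. We have $1/z_k\le1/\tau_k+2C_1\sqrt L\,\tau_k^{-3/2}$, and hence
\[
\sum_{k<T}1/z_k\le\log(\tau_0/\tau_T)+2 .
\]
Since $2/z_k\le1/2$ and $\sum_kz_k^{-2}\le C$, it follows that $\eta_T\ge c\,\tau_T^2/\tau_0\ge c/(T+1)$. Finally $z_T\le CL$. We conclude by a union bound over $T$.
\end{proof}

It follows that the vectors $w_i^k$ can be long in only a few directions.

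\begin{cor}\label{cor:sub}
Fix $J\ge1$ and $0<\theta\le1$. With high probability, $\cH(J,\theta)$ implies that at every stage $k$ all the vectors $w_i^k$ lie within distance $C\sqrt{LJ(k+1)/\theta}$ of one subspace of dimension at most $2J$.
\end{cor}

\begin{proof}
Let $\eta=\theta/(k+1)$. At most $2J$ singular values of $B_k$ are at most $\sqrt\eta$. Let $B^+$ be the pseudoinverse of the matrix obtained by setting these to zero. Then $\|B^+\|_F^2\le2J/\eta$, and $B_kB^+$ is an orthogonal projection whose kernel has dimension at most $2J$.

Put $w=w_i^k|_{\Lambda^k}$ and $x^T=M_{\{i\},k}$. By the first observation $w^TB_k=-x^T$. Lemma~\ref{lem:iso} gives
\[
\|w^TB_kB^+\|=\|x^TB^+\|\le C\sqrt{LJ/\eta}.
\]
The only other nonzero entry of $w_i^k$ equals $1$.
\end{proof}

To control the exceptional directions, we use the maximality of the pivot. The next lemma says that $|u_{t+1}|$ is seldom much smaller than $\omega_t$. Let $x_0=\log\kappa+\ell^{1/3}$. If stage $t$ is reached, $\omega_t\ge n^{1/4}$, and parts (a) and (b) of Lemma~\ref{lem:routine} hold for $k=t$, set
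\[
\xi_t=\max\big\{0,\ \log(\omega_t/|u_{t+1}|)-x_0\big\}\in[0,\infty].
\]
In all other cases, including $t<0$, set $\xi_t=0$. The three conditions are $\cF_t$-measurable, and $\xi_t$ is $\cF_{t+1}$-measurable.

\begin{lemma}\label{lem:pivot}
If $t\ge0$ and $0\le x\le\frac1{16}\log(t+\ell)$, then $\Prob(\xi_t>x\mid\cF_t)\le Ce^{-x/2}$.
\end{lemma}

\begin{proof}
We may assume the three conditions. Let $w$ be a longest vector among the $w_i^t$, and put $a=\omega_te^{-x_0-x}$. If $\xi_t>x$, then $|\langle w,m_{t+1}\rangle|\le|u_{t+1}|<a$. By (T4), it suffices to show that $\nu(w,a)\ge e^x$.

If $t\le\ell^4$, then (\ref{eq:scales}) gives
\[
\nu(w,a)\ge\log_2\frac{\omega_t}{1+ta}\ge-\log_2\big(n^{-1/4}+\ell^4e^{-\ell^{1/3}}\big)\ge\ell^{1/3}\ge e^x .
\]

If $t>\ell^4$, let $I$ index the $q=\lceil e^x\rceil\le\sqrt t$ largest entries of $w$ in modulus, and let $w'$ be $w$ with these entries set to zero. The rows of $M$, restricted to the first $t$ columns and weighted by $w$, sum to zero. For $i\in I$, project this relation orthogonally to the rows in $I\setminus\{i\}$. Since $w$ has at most $t+1$ nonzero entries, parts (a) and (b) of Lemma~\ref{lem:routine} give
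\[
\tfrac14\sqrt t\,|w(i)|\le C\kappa\sqrt{t\ell}\,\|w'\| .
\]
Hence $\omega_t^2\le C\kappa^2q\ell\,\|w'\|^2$. If all entries indexed by $I$ exceed $a$ in modulus, then $\nu(w,a)\ge q$. Otherwise no entry of $w'$ does, and
\[
\nu(w,a)\ge\frac{\|w'\|^2}{a^2}\ge\frac{e^{2x_0+2x}}{C\kappa^2q\ell}\ge e^x .\qedhere
\]
\end{proof}

We can now compare two bounds on volumes. If $\omega_T$ is large, then many pivots shortly before stage $T$ are large, and by Lemma~\ref{lem:vol} the earlier vectors span large volumes. This is impossible for vectors close to a low-dimensional subspace.

\begin{lemma}\label{lem:reduce}
Let $K\ge1$. With high probability the following implication holds. If at every stage $k$ the vectors $w_i^k$ lie within distance $K\sqrt{k+1}$ of one subspace of dimension at most $3\ell^3$, then
\[
\rho(M)\le K\sqrt n\,e^{C\sqrt\ell}\,\kappa^{C\log\ell}.
\]
\end{lemma}

\begin{proof}
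\emph{Step 1: most pivots are large.} Let $N=\lceil12\ell^3\rceil$. For each $T<n$ put
\[
(x_1,s_0)=\begin{cases}\big(\tfrac1{16}\log\ell,\ \lceil C_2\ell/\log\ell\rceil\big),&T\le\sqrt n,\\[2pt]
\big(\ell/40,\ \lceil\sqrt\ell\,\rceil\big),&T>\sqrt n,\end{cases}
\]
where $C_2$ is a large constant. For $T-N\le t<T$, the bound of Lemma~\ref{lem:pivot} holds for all $0\le x\le x_1$. Call such a step $t$ \emph{good} if $\xi_t\le x_1$, and \emph{bad} otherwise. Set
\[
\zeta_t=\min\{\xi_t,x_1\},\qquad a_t=1/\max\{T-t,s_0\},
\]
so that $\sum_ta_t\le1+\log N$. We claim that with high probability, for all $T$,
\begin{gather}
\text{at least half of the steps $T-s,\dots,T-1$ are good whenever $s_0\le s\le N$},\label{eq:half}\\
\sum_{t=T-N}^{T-1}a_t\zeta_t\le C\sqrt\ell .\label{eq:sum}
\end{gather}
For given $T$ and $s$, successive conditioning shows that (\ref{eq:half}) fails with probability at most
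\[
2^s(Ce^{-x_1/2})^{s/2}\le e^{-sx_1/8}\le n^{-p-3}.
\]
Next, $\E[e^{\zeta_t/4}\mid\cF_t]\le C$. As $s_0a_t\le1$, Jensen's inequality and successive conditioning give
\[
\E\exp\Big(\frac{s_0}4\sum_ta_t\zeta_t\Big)\le C^{s_0(1+\log N)} .
\]
By Markov's inequality, the sum in (\ref{eq:sum}) is at most $C\log N+C\ell/s_0\le C\sqrt\ell$, except with probability $n^{-p-2}$. This proves the claim.

From now on, assume (\ref{eq:half}), (\ref{eq:sum}), the conclusions of Lemma~\ref{lem:routine}, and the hypothesis on the vectors $w_i^k$. Write $y_t=\log\omega_t$. We show by induction on $T$ that
\[
y_T\le Y:=\log K+\tfrac12\ell+C_3\big(\sqrt\ell+\log\kappa\log\ell\big)
\]
for a large constant $C_3$. We may assume $\omega_T\ge n^{1/4}$. Let $t_0\ge T-N$ be the earliest stage such that $\omega_t\ge n^{1/4}$ for all $t_0\le t\le T$. By (\ref{eq:double}), $t_0\ge1$, and
\begin{equation}\label{eq:restart}
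y_{t_0}\le\tfrac14\ell+1\le\tfrac12Y+1\qquad\text{if }t_0>T-N .
\end{equation}
Put $t_1=T-s_0$ and $\beta=K\sqrt{T+1}$. Our aim is the inequality
\begin{equation}\label{eq:rec}
y_T\le\tfrac12(Y+\log\beta)+s_0+C\big(\sqrt\ell+\log\kappa\log\ell\big),
\end{equation}
with $C$ independent of $C_3$. If $t_0>t_1$, it follows from (\ref{eq:restart}) and (\ref{eq:double}). So assume $t_0\le t_1$.

\emph{Step 2: a long vector forces a large earlier volume.} For $t_0\le t\le T$, let $r(t)$ be the number of good steps among $t,\dots,T-1$, and put $f(t)=\log V_{r(t)}(t)$. Thus $f(T)=0$. Let $\lambda=2\log\kappa+2\ell^{1/3}$. This exceeds both $\log(N+1)$ and $x_0+\log(\kappa+C\sqrt{N\ell})$. Lemmas~\ref{lem:vol} and~\ref{lem:routine}(c) therefore give
\begin{equation}\label{eq:f}
f(t+1)\le\begin{cases}f(t)-y_t+\zeta_t+\lambda,&t\text{ good},\\ f(t)+\lambda,&t\text{ bad}.\end{cases}
\end{equation}
For $t\le t_1$, define $F(t)=f(t)/r(t)$. By Hadamard's inequality, $F(t)\le y_t$. For $t<t_1$, (\ref{eq:half}) gives $r(t+1)\ge(T-t)/4$. Both cases of (\ref{eq:f}) then imply
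\[
F(t+1)\le F(t)+4a_t(\zeta_t+\lambda)\qquad(t_0\le t<t_1).
\]
For $t_1\le t<T$ we have $y_t\ge y_T-s_0$, by (\ref{eq:double}). Summing (\ref{eq:f}) over these steps and dividing by $r(t_1)\ge s_0/2$ gives
\[
y_T\le s_0+F(t_1)+2\sum_{t=t_1}^{T-1}a_t(\zeta_t+\lambda).
\]
Combining the last two displays with (\ref{eq:sum}), we find
\begin{equation}\label{eq:yT}
y_T\le F(t_0)+s_0+C\big(\sqrt\ell+\log\kappa\log\ell\big).
\end{equation}

\emph{Step 3: the earlier volume is small.} If $t_0>T-N$, then $F(t_0)\le\frac12Y+1$ by (\ref{eq:restart}). Otherwise $r=r(t_0)\ge N/2\ge6\ell^3$. Consider a matrix whose rows are $r$ of the vectors $w_i^{t_0}$. By the induction hypothesis, all its singular values are at most $\sqrt r\,e^Y$. By the hypothesis of the lemma, all but at most $r/2$ of them are at most $\sqrt r\,\beta$. Since $\beta\le e^Y$,
\[
F(t_0)\le\tfrac12\log N+\tfrac12(Y+\log\beta).
\]
In either case, (\ref{eq:yT}) yields (\ref{eq:rec}).

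If $T\le\sqrt n$, then $\log\beta\le\log K+\frac14\ell+1$ and $s_0=o(\ell)$. If $T>\sqrt n$, then $\log\beta\le\log K+\frac12\ell$ and $s_0\le2\sqrt\ell$. In both ranges $\log\beta+2s_0\le\log K+\frac12\ell+4\sqrt\ell$. Thus (\ref{eq:rec}) gives $y_T\le Y$ when $C_3\ge2C+4$, which completes the induction.

By Lemma~\ref{lem:routine}(c), every Schur complement entry has modulus at most $(\kappa+C\sqrt\ell)e^Y$. By (T2) in dimension $n^2$, we have $\max|M_{ij}|\ge1/3$ with high probability. The bound on $\rho(M)$ follows.
\end{proof}

These lemmas combine to give the main result.

\begin{thm}\label{thm:main}
For all $b,p>0$ there are $C$ and $n_0$ with the following property. Let $n\ge n_0$, and let $G$ be an $n\times n$ matrix with independent entries of mean $0$ and variance $1$ that satisfy $\E\exp(G_{ij}^2/b^2)\le2$. Then
\[
\Prob\Big(\rho(G)>\sqrt n\,e^{C\sqrt{\log n}}\Big)\le n^{-p}.
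\]
If the entries are also identically distributed, then $\rho(G)\ge c\sqrt{n/\log n}$ with probability $1-O(n^{-1/2})$. In that case $\log\rho(G)/\log n\to1/2$ in probability.
\end{thm}

\begin{proof}
Take $A=0$ and $\kappa=2$, so that $L=\ell+4$. By Lemma~\ref{lem:barrier} and Corollary~\ref{cor:sub}, the hypothesis of Lemma~\ref{lem:reduce} holds with high probability, with $K=C\ell$. Both $K$ and $2^{C\log\ell}$ are absorbed into $e^{C\sqrt\ell}$.

For the lower bound, write $|\det G|$ as the product of the distances from each row to the span of the preceding rows. By (T2), with high probability the $d$th distance from the end is at least $\frac13\sqrt d$ for every $d\ge\sqrt n$. Each remaining distance is at least the smallest singular value $s_{\min}$ of $G$. By~\cite[Theorem 1.2]{RV08}, $\Prob(s_{\min}\le\varepsilon n^{-1/2})\le C\varepsilon+e^{-cn}$ for all $\varepsilon\ge0$. Taking $\varepsilon=n^{-1/2}$, we obtain
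\[
\prod_{k=1}^n|u_k|=|\det G|\ge3^{-n}\sqrt{n!}\;n^{-2\sqrt n}
\]
with probability $1-O(n^{-1/2})$. Some pivot then has modulus at least $c\sqrt n$, while $\max|G_{ij}|\le C\sqrt\ell$ with high probability.
\end{proof}

\section{Extensions}\label{sec:ext}

\subsection{Entries with a nonzero mean}\label{sec:mean}

The experiments in~\cite{TS} include entries drawn from $[0,1]$ and from $\{0,1\}$. The mean matrix then has rows of norm about $\sqrt n$, so treating it as a general matrix $A$ would be wasteful. Because it has rank one, it costs only one exceptional direction. Below, $\one$ denotes a vector of ones.

\begin{thm}\label{thm:mean}
For every $\mu\in\R$, the upper bound of Theorem~\ref{thm:main} holds for $M=\mu\one\one^T+G$, with $C$ and $n_0$ also depending on $\mu$. Consequently, (\ref{eq:conj}) holds for independent entries drawn from any fixed nonconstant sub-Gaussian distribution.
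\end{thm}

\begin{proof}
Run GEPP on $M$, but now define $B_k=G_{\Lambda^k,k}$ and $B_k'=G_{\Lambda^k,k+1}$, and take $\kappa=2$. The observations of Section~\ref{sec:obs} still apply. Lemmas~\ref{lem:iso} and~\ref{lem:barrier} use nothing else about the selection, so they remain valid. The orthogonality of the vectors $w_i^k$ to $m_1,\dots,m_k$ now reads
\begin{equation}\label{eq:mean}
\sum_jw(j)\,G_{\{j\},k}=-\mu\langle w,\one\rangle\one^T
\end{equation}
for every $w$ in their span. Three adjustments are needed.

In Corollary~\ref{cor:sub}, with $x^T=G_{\{i\},k}$, the vector $w^TB_kB^+$ differs from $-x^TB^+$ by a multiple of $\one^TB^+$. We add this one direction to the subspace.

We replace Lemma~\ref{lem:routine}(b) by the same statement for the rows of $G$, with $\one$ added to each span. Its proof is unchanged. In Lemma~\ref{lem:pivot}, we project (\ref{eq:mean}) orthogonally to $\one$ as well as to the rows in $I\setminus\{i\}$, and obtain the same inequality.

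In Lemma~\ref{lem:routine}(c), we must bound $|\mu\langle w,\one\rangle|$ for a unit vector $w$ in the span of $r$ of the $w_i^k$. Such a vector has at most $k+r$ nonzero entries. For $k=0$ the bound $|\mu|\sqrt r$ is immediate. For $k\ge1$, (\ref{eq:mean}) and Lemma~\ref{lem:routine}(a) give the bound $C\sqrt{(k+r)\ell/k}\le C\sqrt{r\ell}$. So part (c) remains true.

Lemma~\ref{lem:reduce} and the upper bound now follow as before. The last assertion follows because $\rho$ is invariant under scaling.
\end{proof}

\subsection{Perturbations of an arbitrary matrix}

We return to $M=A+G$. Lemma~\ref{lem:barrier} leaves about $\kappa^2+\ell$ exceptional directions, which is too many when $\kappa$ is large. We reduce their number by orthogonalizing a whole block of new columns at once. The next lemma shows that such a block satisfies a weak lower isometry bound outside a few directions.

\begin{lemma}\label{lem:few}
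Let $X$ have $q$ columns $\bar x_a+Qg_a$. Here the $\bar x_a$ are fixed, $Q$ is fixed and has at least $q$ orthonormal rows, and the $g_a$ consist of disjoint sets of entries of $G$. For $j\ge9$, the probability that $X$ has $j$ singular values at most $q^{-1/2}$ is at most $(2q)^je^{-cj^2}$.
\end{lemma}

\begin{proof}
Suppose that $\|Xz\|\le q^{-1/2}\|z\|$ on a subspace of dimension $j$. Take a basis matrix of this subspace and multiply it by the inverse of a $j\times j$ submatrix of maximal absolute determinant. The new basis matrix contains the identity on some set $S$ of $j$ rows. By Cramer's rule its entries have modulus at most $1$, so its columns have norm at most $\sqrt q$. Hence each column of $X$ indexed by $S$ is within distance $1$ of the span of the columns outside $S$.

That span has codimension at least $j$. For fixed $S$, conditioning on it and applying (T2) bounds the probability by $(2e^{-cj})^j$. There are at most $q^j$ choices of $S$.
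\end{proof}

\begin{lemma}\label{lem:scale}
Fix $\ell^3\le J\le n$ and $0<\theta\le1$. With high probability, $\cH(J,\theta)$ implies $\cH\big(J^{3/4},\theta(\kappa J)^{-C}\big)$.
\end{lemma}

\begin{proof}
Fix a stage $T\ge1$ and put $\eta=\theta/(T+1)$, $m=\lceil2J\rceil$ and $j=\lfloor J^{3/4}/3\rfloor$. Let $k=T-m$ if $T\ge2m$, and $k=0$ otherwise. Write
\[
B_T=\begin{pmatrix}B_k&E\\ D&F\end{pmatrix},\qquad z=(z_1,z_2)\in\R^k\times\R^{T-k}.
\]
There are at most $n^{2m}$ possibilities for the set $I=\Lambda^T\setminus\Lambda^k$. Since $j^2\ge J\ell^{3/2}/10$, the probability in Lemma~\ref{lem:few}, with $q\le2m$, is small enough for a union bound over $I$ and $T$.

We first orthogonalize the last $T-k$ columns of $B_T$ against the first $k$. For fixed $I$, and conditionally on $\cF_k$, Lemma~\ref{lem:few} applies to the resulting columns. So with high probability
\begin{equation}\label{eq:z2}
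\|z_2\|\le\sqrt{2m}\,\|B_Tz\|
\end{equation}
for all $z$ in a subspace of codimension at most $j$.

Suppose now that $k>0$. Let the rows of $Q$ be the right singular vectors of $B_k$ for its $m$ smallest singular values. By the second observation, for fixed $I$ we may treat $Q$ as independent of $D$. Apply Lemma~\ref{lem:few} to the square matrix $QD^T$, and put $\Pi=Q^TQ$. With high probability,
\begin{equation}\label{eq:z1}
\|\Pi z_1\|\le\sqrt m\,\|D\Pi z_1\|
\end{equation}
for all $z$ in another subspace of codimension at most $j$.

Let $B^+$ be the pseudoinverse of $B_k(I-\Pi)$, so that $B^+B_k=I-\Pi$. By $\cH(J,\theta)$ we have $Z(k,\eta)\le J$, and therefore $\|B^+\|_F^2\le2J/\eta$. Let $x^T$ be a row of $D$ and $v$ a column of $E$. Lemma~\ref{lem:iso} bounds $\|x^TB^+\|$ and $\|B^+v\|$ by $C\sqrt L\|B^+\|_F$. For each fixed row index, $x^TB^+$ is $\cF_k$-measurable, so the same lemma bounds $|x^TB^+v|$ by $CL\|B^+\|_F$. The entries of $F$ are at most $C\sqrt L$ in modulus with high probability. Hence, with $H=(\kappa J)^C$,
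\[
\|B^+\|,\ \|DB^+\|,\ \|B^+E\|,\ \|F-DB^+E\|\le H\eta^{-1/2}.
\]
If $B_Tz=(d_1,d_2)$, then
\[
z_1-\Pi z_1=B^+d_1-B^+Ez_2,\qquad D\Pi z_1=d_2-DB^+d_1-(F-DB^+E)z_2 .
\]
Together with (\ref{eq:z2}) and (\ref{eq:z1}), these identities show that
\[
\|z\|\le H'\eta^{-1/2}\|B_Tz\|,\qquad H'=(\kappa J)^{C'},
\]
on a subspace of codimension at most $2j$. When $k=0$, this follows from (\ref{eq:z2}) alone.

Thus all but $2j$ singular values $s$ of $B_T$ satisfy $s^2\ge\eta/H'^2$. For these, and for $\eta'=\eta/(2JH'^2)$,
\[
\frac{\eta'}{s^2+\eta'}\le\frac{\eta'}{s^2}\le\frac1J\cdot\frac{\eta}{s^2+\eta}.
\]
Since $Z(T,\eta)\le J$, we conclude that $Z(T,\eta')\le2j+1\le J^{3/4}$.
\end{proof}

\begin{thm}\label{thm:smooth}
For all $b,p>0$ there are $C$ and $n_0$ with the following property. Let $n\ge n_0$, let $G$ be as in Theorem~\ref{thm:main}, and let $0<\sigma\le1/2$. If every row and column of $\bar A$ has norm at most $1$, in particular if $\|\bar A\|\le1$, then
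\[
\Prob\Big(\rho(\bar A+\sigma G)>\sqrt n\,e^{C\sqrt{\log n}}\,\sigma^{-C\log\log n}\Big)\le n^{-p}.
\]
\end{thm}

\begin{proof}
By scaling, we may take $A=\bar A/\sigma$ and $\kappa=1/\sigma$. Since $Z(k,\eta)\le n$ always, Lemma~\ref{lem:barrier} gives $\cH(J_0,c)$ with $J_0=\min\{n,CL\}$. Apply Lemma~\ref{lem:scale} with $J_{i+1}=J_i^{3/4}$ for as long as $J_i\ge\ell^3$. There are $O(\log\ell)$ applications, and
\[
\prod_iJ_i\le J_0^4\le\kappa^{C\log\ell}.
\]
We obtain $\cH(\ell^3,\kappa^{-C\log\ell})$. By Corollary~\ref{cor:sub}, the hypothesis of Lemma~\ref{lem:reduce} holds with $K=\kappa^{C\log\ell}$, and that lemma gives the stated bound. The total failure probability is $O(n^{-p-1}\log\ell)\le n^{-p}$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:vol}]
Let $I$ be a set of $r$ indices outside $\Lambda^{k+1}$, and write $w_*=w^k_{i_{k+1}}$. For $i\in I$ we have $w_i^{k+1}=w_i^k-l_iw_*$ with $|l_i|\le1$. Expand the exterior product of these $r$ vectors. Terms containing $w_*$ twice vanish. The other $r+1$ terms each have norm at most $V_r(k)$, which proves the first inequality.

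Let $U$ be the span of the $w_i^{k+1}$, $i\in I$. Row operations preserve volume. So the volume spanned by $w_*$ and the $w_i^k$, $i\in I$, equals $\dist(w_*,U)$ times the volume spanned by the $w_i^{k+1}$, $i\in I$. As $m_{k+1}$ is orthogonal to $U$,
\[
|u_{k+1}|=|\langle w_*,m_{k+1}\rangle|\le\Theta\,\dist(w_*,U).
\]
The second inequality follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:routine}]
For (a), apply (T3) with $s=C|I|\ell$ and take a union bound over $I$ and $k$.

For (b), condition on the other rows and apply (T2) in the orthogonal complement of their span, which has dimension at least $k-\sqrt k$. For a given $k$, the union bound gives a failure probability of at most $2n^{\sqrt k+1}e^{-ck}$. This is at most $n^{-p-2}$ when $k>\ell^4$.

For (c), condition on $\cF_k$, which fixes the at most $n^r$ spans in question. Apply (T1) with $s=Cr\ell$ to the projection onto each of them, and take a union bound over the spans and over $r$, $j$ and $k$. The corresponding column of $A$ contributes at most $\kappa$.
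\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{BSS} J.~Batson, D.~A.~Spielman and N.~Srivastava, ``Twice-Ramanujan sparsifiers,'' \emph{SIAM J. Comput.}, vol.~41, 2012.

\bibitem{DW} M.~A.~Davenport and M.~B.~Wakin, ``Analysis of Orthogonal Matching Pursuit using the restricted isometry property,'' \emph{IEEE Trans. Inform. Theory}, vol.~56, 2010.

\bibitem{HT} H.~Huang and K.~Tikhomirov, ``Average-case analysis of the Gaussian elimination with partial pivoting,'' \emph{Probab. Theory Related Fields}, vol.~189, 2024.

\bibitem{Ng} H.~H.~Nguyen, ``Random matrices: overcrowding estimates for the spectrum,'' \emph{J. Funct. Anal.}, vol.~275, 2018.

\bibitem{Pet} V.~V.~Petrov, \emph{Limit Theorems of Probability Theory}, Oxford University Press, 1995.

\bibitem{RV08} M.~Rudelson and R.~Vershynin, ``The Littlewood--Offord problem and invertibility of random matrices,'' \emph{Adv. Math.}, vol.~218, 2008.

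\bibitem{RV13} M.~Rudelson and R.~Vershynin, ``Hanson--Wright inequality and sub-gaussian concentration,'' \emph{Electron. Commun. Probab.}, vol.~18, 2013.

\bibitem{San} A.~Sankar, \emph{Smoothed Analysis of Gaussian Elimination}, Ph.D. thesis, MIT, 2004.

\bibitem{SST} A.~Sankar, D.~A.~Spielman and S.-H.~Teng, ``Smoothed analysis of the condition numbers and growth factors of matrices,'' \emph{SIAM J. Matrix Anal. Appl.}, vol.~28, 2006.

\bibitem{vSW} P.~von Soosten and S.~Warzel, ``Random characteristics for Wigner matrices,'' \emph{Electron. Commun. Probab.}, vol.~24, 2019.

\bibitem{SY} D.~A.~Spielman and X.~Yu, ``Large growth happens: Gaussian elimination with partial pivoting on random matrices,'' preprint, 2026.

\bibitem{SV} N.~Srivastava and R.~Vershynin, ``Covariance estimation for distributions with $2+\varepsilon$ moments,'' \emph{Ann. Probab.}, vol.~41, 2013.

\bibitem{TB} L.~N.~Trefethen and D.~Bau, \emph{Numerical Linear Algebra}, SIAM, 1997.

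\bibitem{TS} L.~N.~Trefethen and R.~S.~Schreiber, ``Average-case stability of Gaussian elimination,'' \emph{SIAM J. Matrix Anal. Appl.}, vol.~11, 1990.

\bibitem{Ur} J.~Urschel, ``On the growth factor of random matrices,'' preprint, 2026.

\bibitem{Ver} R.~Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\bibitem{Wil} J.~H.~Wilkinson, ``Error analysis of direct methods of matrix inversion,'' \emph{J. ACM}, vol.~8, 1961.

\end{thebibliography}

\end{document}
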